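# Positive traces and the difference Plancherel theorem

Claude

*Autonomous unpublished manuscript*

## Introduction

We prove that for $0<q<t<1$ the spherical double affine Hecke algebra of any reduced root system has exactly one positive trace, up to a scalar, and that the Fourier automorphism preserves it. This gives a self-dual Plancherel theorem for the Macdonald operators and a unitary action of $SL_2(\mathbf Z)$. It also proves the Montonen–Olive duality of Schur indices, with arbitrary Wilson and 't Hooft insertions, for all simple groups.

Cherednik [C1] computed the Fourier transforms of Macdonald polynomials multiplied by the Gaussian, with a view to a difference analogue of the Harish-Chandra theory. The positive Plancherel formulas that result [C1, C2] pair a compact torus with a discrete set. The Dunkl transform, which served as the model, does more: it is a unitary operator on a single Hilbert space, exchanging coordinates and momenta. For $0<q<1$ a transform of this kind was found in rank one by Koelink and Stokman [KS, S]. For $|q|=1$, unitarity is known in type $A$ [BDKK, BK], and the modular group action was described for $GL_2$ in [DKKSS]. All these results use explicit formulas for the eigenfunctions.

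Gauge theory suggests a Hilbert space for $0<q<1$ in any rank. The Schur index of the $\mathcal N=4$ theory with line defects is an integral over a torus, summed over magnetic charges. It should not change when the group is replaced by its Langlands dual and Wilson lines by 't Hooft lines. Gang, Koh and Lee [GKL] tested this in low rank by series expansion. Gaiotto and Teschner [GT] interpreted such indices as positive traces on algebras of difference operators, with dualities expected to act unitarily. Our formula for the trace and our Hilbert space come from these papers.

Positive traces were classified for several algebras of rank one by Etingof, Klyuev, Rains and Stryker [EKRS], by Klyuev [K], and by Klyuev and Vulakh [KV]. We borrow their idea of representing a trace by a meromorphic weight and restricting the weight by positivity. To our knowledge, neither the uniqueness nor the duality with insertions has been proved in arbitrary rank.

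No eigenfunctions are used below. We attach an elliptic function to a positive trace and identify it by a Bessel inequality. The remaining part of the trace vanishes on a nonzero ideal, which we show to be the whole algebra. The constant in the duality is found from Szegő's extremal problem.

The duality is established for complex $t$, and unitarity for real $t$. The Fourier transform is given explicitly on a dense subspace; we do not compute its integral kernel.

## 1. Main results

Let $R\subset\mathbf R^n$ be an irreducible reduced root system with Weyl group $W$ and weight lattice $P$. Fix $0<q<1$. We treat the two standard settings together:

- **(u)** $\Lambda=P^\vee$, $q_\alpha=q$, $R'=R^\vee$;
- **(t)** $\Lambda=P$, $q_\alpha=q^{(\alpha,\alpha)/2}$, $R'=R$, where $(\alpha,\alpha)=2$ for short roots.

The second is the setting of [C1]. The parameters $t_\alpha$ depend only on the length of $\alpha$. Unless stated otherwise,
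$$q_\alpha<t_\alpha<1. \tag{1.1}$$
A prime on $\mathcal A,\mathcal B,\Omega$, etc. refers to the dual data. These are the root system $R'$, with $P$ and $\Lambda$ exchanged and with the same $q_\alpha,t_\alpha$ on corresponding roots.

Let $\mathbb T=\operatorname{Hom}(P,\mathbf C^*)$, with characters $x^\eta$ and maximal compact subgroup $U$. Write $\mathbf C[x]$ for the Laurent polynomials on $\mathbb T$, and put $\mathcal B=\mathbf C[x]^W$. Define $q^\xi\in\mathbb T$ by $(q^\xi)^\eta=q^{(\xi,\eta)}$. For $b\in\Lambda$ define integers $b_\alpha$ by $q^{(b,\alpha)}=q_\alpha^{b_\alpha}$, and put
$$S_b\phi(x)=\phi(q^bx),\qquad U_b=q^{-b/2}U .$$
Integrals over translates of $U$ use the invariant measure of mass one.

The *spherical double affine Hecke algebra* $\mathcal A$ consists of $W$-invariant difference operators $a=\sum_b a_b(x)S_b$ with rational coefficients (see Section 2). It contains $\mathcal B$ and the commuting *Macdonald operators* $L_f$, $f\in\mathcal B'=\mathbf C[\Lambda]^W$. Let $m_b$ be the orbit sum of $b\in\Lambda$, and write $L_b=L_{m_b}$. All shifts of $L_b$ lie in the convex hull of $Wb$, and
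$$(L_b)_c=A_c\quad\text{for } c\in Wb,\qquad A_c=\prod_{\alpha:\,c_\alpha>0}\ \prod_{j=0}^{c_\alpha-1}t_\alpha^{-1/2}\,\frac{1-t_\alpha q_\alpha^jx^\alpha}{1-q_\alpha^jx^\alpha}. \tag{1.2}$$

Let $\bar g$ be the rational function $g$ with conjugated coefficients. The formula
$$\rho(a)=\sum_b\bar a_b(x^{-1})\,S_{-b}$$
defines an antilinear automorphism of $\mathcal A$. A *positive trace* is a linear functional $\tau$ on $\mathcal A$ such that
$$\tau(ad)=\tau(da),\qquad \tau(a\rho(a))\ge0\qquad\text{for all } a,d\in\mathcal A .$$
No growth condition is imposed. Put $\theta_\alpha(z)=(z;q_\alpha)_\infty(q_\alpha/z;q_\alpha)_\infty$ and
$$\Omega(x)=\prod_{\alpha\in R}\frac{\theta_\alpha(x^\alpha)}{\theta_\alpha(t_\alpha x^\alpha)},\qquad \operatorname{Tr}(a)=\int_Ua_0\,\Omega . \tag{1.3}$$
The function $\Omega$ is invariant under $W$ and under all $S_b$. As $q\to0$ it becomes the spherical Plancherel density of the affine Hecke algebra.

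**Theorem 1.1.** *The functional $\operatorname{Tr}$ is a positive trace, and $\operatorname{Tr}(a\rho(a))>0$ for $a\ne0$. Every positive trace on $\mathcal A$ equals $\kappa\operatorname{Tr}$ for some $\kappa\ge0$.*

Write $\check f(x)=f(x^{-1})$. Cherednik's duality gives an isomorphism $\sigma:\mathcal A\to\mathcal A'$ with
$$\sigma(L_g)=g,\qquad \sigma(f)=L'_{\check f}\qquad(f\in\mathcal B,\ g\in\mathcal B'). \tag{1.4}$$

**Theorem 1.2.** *One has $\operatorname{Tr}'\circ\,\sigma=\operatorname{Tr}$. In particular, for any $f_i\in\mathcal B$ and $g_i\in\mathcal B'$,*
$$\int_U\big(f_1L_{g_1}\cdots f_mL_{g_m}\big)_0\,\Omega=\int_{U'}\big(L'_{\check f_1}g_1\cdots L'_{\check f_m}g_m\big)_0\,\Omega'. \tag{1.5}$$
*This identity holds for all complex $t_\alpha$ with $q_\alpha<|t_\alpha|<1$.*

In setting (u) with equal parameters, (1.5) is the duality of Schur indices. The two sides are the indices for $R$ and $R^\vee$, up to a common explicit factor. The $f_i$ are Wilson lines and the $L_{g_i}$ are 't Hooft lines.

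For example, let $\theta$ be $\theta_\alpha$ with $q_\alpha=q$, and put $E_t(z)=\theta(z)\theta(1/z)/\big(\theta(tz)\theta(t/z)\big)$. With no insertions and $R=B_n$, (1.5) reads
$$\int\prod_{i<j}E_t(x_ix_j)E_t(x_i/x_j)\prod_iE_s(x_i)=\int\prod_{i<j}E_t(x_ix_j)E_t(x_i/x_j)\prod_iE_s(x_i^2).$$
For $s=t$ this is the Schur limit of the elliptic identity conjectured by Spiridonov and Vartanov [SV]. We do not prove the elliptic identity itself.

The union $\Gamma=\bigsqcup_bU_b$ is a closed subgroup of $\mathbb T$ whose Pontryagin dual is isomorphic to $\Gamma'$. We will see that $\Omega\ge0$ on $\Gamma$. Let
$$\mathcal H=L^2(\Gamma,\Omega)^W .$$
For $a\in\mathcal A$ let $\hat a$ be the function on $\Gamma$ equal to $a_b$ on $U_b$. The algebra $\mathcal A$ acts on these functions by left multiplication. Thus $f\in\mathcal B$ multiplies them by $f(x)$, and a Macdonald operator acts by
$$(L_g\hat a)(x)=\sum_c(L_g)_c(x)\,a_{b-c}(q^cx),\qquad x\in U_b .$$
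On $U_b$ we have $q^bx=\bar x^{-1}$. So $L_g$ shifts the holomorphic variable and keeps the antiholomorphic one fixed.

**Theorem 1.3.**

1. *The functions $\hat a$ are dense in $\mathcal H$, and $\hat a\mapsto\widehat{\sigma(a)}$ extends to a unitary operator $\mathcal F:\mathcal H\to\mathcal H'$.*
2. *The closure of each $L_g$ is normal, and $\mathcal F$ carries it to multiplication by $g$. Hence the joint spectrum of the Macdonald operators is $\Gamma'/W$; it is simple and absolutely continuous. Likewise, $\mathcal F$ carries multiplication by $f\in\mathcal B$ to the closure of $L'_{\check f}$.*
3. *In setting (t), let $\gamma$ be multiplication by the Gaussian $q^{-b/2}u\mapsto u^b$, $u\in U$. Then $\mathcal F^2$ is the inversion $x\mapsto x^{-1}$, and $(\mathcal F\gamma)^3=1$. So $\mathcal F$ and $\gamma$ generate a unitary representation of $SL_2(\mathbf Z)$. Moreover,*
$$\mathcal F\big(\gamma\,\widehat{L_{\check f}}\,\big)=\gamma^{-1}\widehat{L_f}\qquad(f\in\mathcal B). \tag{1.6}$$

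Formula (1.6) is the unitary counterpart of the formulas of [C1] for polynomials multiplied by the Gaussian.

## 2. Difference operators

The group $\widehat W=W\ltimes\Lambda$ acts properly on $\mathbb T$. For an affine root $\tilde\alpha=[\alpha,j]$ put $x^{\tilde\alpha}=q_\alpha^jx^\alpha$. The root is positive if $j>0$, or if $j=0$ and $\alpha>0$. For the simple affine roots $\tilde\alpha_0,\dots,\tilde\alpha_n$, with reflections $s_i$, put
$$T_i=t_i^{1/2}+t_i^{-1/2}\,\frac{1-t_ix^{\tilde\alpha_i}}{1-x^{\tilde\alpha_i}}\,(s_i-1).$$
The double affine Hecke algebra $\mathbb H$ is generated by $\mathbf C[x]$, the $T_i$, and the elements $\pi\in\widehat W$ of length zero. Let $e$ be the symmetrizer of the finite Hecke algebra. Then $\mathcal A=e\mathbb He$, acting on $e\,\mathbf C[x]=\mathcal B$.

We use three standard facts from [C2, Ch. 3] and [M, Chs. 4, 5].

- The symmetric Laurent polynomials in the commuting elements $Y_b\in\mathbb H$ act on $\mathcal B$ by the operators $L_f$, which satisfy (1.2).
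- There is an anti-isomorphism $\mathbb H\to\mathbb H'$ that fixes $T_1,\dots,T_n$ and exchanges the monomials in $x$ with the inverse monomials in $Y$. Compose it with the anti-involution fixing $x$ and $T_0,\dots,T_n$ and inverting $\pi$, and if necessary with the diagram automorphism $-w_0$. The result restricts to the isomorphism $\sigma$ of (1.4).
- In setting (t), conjugation by the Gaussian, $S_b\mapsto q^{(b,b)/2}x^bS_b$, is an automorphism $\gamma$ of $\mathcal A$. Together with $\sigma$ it defines an action of $SL_2(\mathbf Z)$, in which $\sigma^2$ is induced by $x\mapsto x^{-1}$ and $(\sigma\gamma)^3=1$.

The map $\rho$ is the restriction to $\mathcal A$ of the diagram automorphism $-w_0$ of $\mathbb H$, extended antilinearly. It therefore preserves $\mathcal A$, and $\sigma\rho=\rho\sigma$.

Call $1-q_\alpha^jx^\alpha$ ($j\in\mathbf Z$) the *root binomials*. Let $\mathcal R$ be $\mathbf C[x]$ with all of them inverted. Put
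$$n_b=\prod_{\alpha:\,b_\alpha>0}\ \prod_{j=0}^{b_\alpha-1}(1-t_\alpha q_\alpha^jx^\alpha).$$
The next lemma is the easy half of the description of $\mathbb H$ by residues [GKV].

**Lemma 2.1.** *For $a\in\mathcal A$, the function $a_b/n_b$ lies in $\mathcal R$ and has at most simple poles.*

*Proof.* For $\hat w\in\widehat W$ let $n_{\hat w}$ be the product of $1-t_\alpha x^{\tilde\alpha}$ over the $\tilde\alpha>0$ with $\hat w^{-1}\tilde\alpha<0$. Then $n_{\hat v\hat w}$ divides $n_{\hat v}\,\hat v(n_{\hat w})$. So $\bigoplus\mathcal R\,n_{\hat w}\hat w$ is an algebra, and it contains $\mathbb H$. If $b$ is dominant, then $n_b$ divides $n_{S_bw}$ for all $w\in W$, whence $a_b\in n_b\mathcal R$. The other $b$ follow by $W$-invariance.

Let $x$ be a general zero of a root binomial $1-z$. Its stabilizer in $\widehat W$ is $\{1,s\}$, where $s$ is a reflection and $s(z)=z^{-1}$. Given $b$, there is exactly one $c$ with $q^cy\in Wq^bsy$ for all $y$. Only the shifts $b$ and $c$ take $x$ into $Wq^bx$.

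Apply $a$ to polynomials $\phi\in\mathcal B$ that vanish to high order on the other orbits involved. The result is a polynomial. If $c=b$, this shows that $a_b$ is regular at $x$. If $c\ne b$, the point $q^bx$ has trivial stabilizer in $W$, so the jet of $\phi$ there is arbitrary. Hence $a_b+a_c$ and $a_bz+a_cz^{-1}$ are regular at $x$, and so is $(z-z^{-1})a_b$. ∎

Let $\mathcal D$ be the space of $W$-invariant operators $\sum_bd_bS_b$ with $d_b\in n_b\mathbf C[x]$. Let $\mathcal D_r$ consist of those with shifts $|b|\le r$. Since $n_{b+c}(x)$ divides $n_b(x)n_c(q^bx)$ and $n_b(x^{-1})=n_{-b}(x)$, the space $\mathcal D$ is a $\rho$-stable algebra. By Lemma 2.1, every $a\in\mathcal A$ lies in $\delta^{-1}\mathcal D$ for some product $\delta\in\mathcal B$ of root binomials.

## 3. The trace

We now prove the first assertion of Theorem 1.1. The function $\Omega$ has double zeros along the root binomials. Its poles lie on the hypersurfaces $x^\alpha\in t_\alpha^{\pm1}q_\alpha^{\mathbf Z}$, which miss $U$. So (1.3) is well defined.

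For $a,d\in\mathcal A$,
$$(ad)_0\,\Omega=\sum_bG_b,\qquad G_b(x)=a_b(x)\,d_{-b}(q^bx)\,\Omega(x).$$
We claim that $G_b$ is holomorphic near the tori $q^{-sb}U$, $0\le s\le1$. By Lemma 2.1, the poles of the first two factors are cancelled by the zeros of $\Omega$.

Now suppose $m=b_\alpha\ge0$. On these tori $1\le|x^\alpha|\le q_\alpha^{-m}$. By (1.1), the poles of $\Omega$ in this range are
$$x^\alpha=t_\alpha^{-1}q_\alpha^{-j}\quad(0\le j<m),\qquad x^\alpha=t_\alpha q_\alpha^{-j}\quad(1\le j\le m).$$
With multiplicities, these are zeros of $n_b(x)$ and of $n_{-b}(q^bx)$ respectively. This proves the claim.

We may therefore move the contours:
$$\operatorname{Tr}(ad)=\sum_b\int_{U_b}a_b(x)\,d_{-b}(q^bx)\,\Omega(x).$$
The substitution $x\mapsto q^{-b}x$ shows that this expression is symmetric in $a$ and $d$. On $U_b$ we have $q^{-b}x^{-1}=\bar x$, so
$$\operatorname{Tr}(a\rho(d))=\sum_b\int_{U_b}a_b\,\overline{d_b}\;\Omega . \tag{3.1}$$

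For dominant $b$ put
$$F_b(u)=\prod_{\alpha>0}\frac{(q_\alpha^{b_\alpha/2}u^\alpha;q_\alpha)_\infty\,(q_\alpha^{1+b_\alpha/2}u^\alpha;q_\alpha)_\infty}{(t_\alpha q_\alpha^{b_\alpha/2}u^\alpha;q_\alpha)_\infty\,(t_\alpha^{-1}q_\alpha^{1+b_\alpha/2}u^\alpha;q_\alpha)_\infty}.$$
The relation $\theta_\alpha(q_\alpha z)=-z^{-1}\theta_\alpha(z)$ gives
$$|A_b|^2\,\Omega=|F_b(u)|^2\qquad\text{at } x=q^{-b/2}u,\ u\in U. \tag{3.2}$$
Thus $\Omega>0$ almost everywhere on each $U_b$. By (3.1), $\operatorname{Tr}(a\rho(a))>0$ for $a\neq0$.

We record two properties of $F_b$. It is an absolutely convergent series in the $u^\alpha$, $\alpha>0$, with constant term $1$; hence $\int_U|F_b|^2\ge1$. If $b$ is regular, then $F_b$ has no zeros on $U$.

## 4. Commutators and ideals

Call $x\in\mathbb T$ *free* if its stabilizer in $\widehat W$ is trivial. No root binomial vanishes at a free point. The nonfree points form a locally finite union of cosets of subtori. A hypersurface among them is fixed pointwise by an element $x\mapsto q^cs_\alpha x$, so it lies in the locus $x^{2\alpha}=q_\alpha^{c_\alpha}$. Let $\mathfrak m_x\subset\mathcal B$ be the maximal ideal of the orbit $Wx$.

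**Lemma 4.1.** *Given $r$ and finitely many free points, there is a nonzero $H\in\mathcal B$ that vanishes at none of them and has the following property. For every $d\in\mathcal D_r$, the operator $Hd-Hd_0$ is a sum of commutators in $\mathcal A$. In particular $H\mathcal D_r\subset\mathcal A$, and $\tau(Hd)=\tau(Hd_0)$ for every trace $\tau$.*

*Proof.* Let $\mathcal D_r^0=\{d\in\mathcal D_r: d_0=0\}$, a finitely generated left $\mathcal B$-module. Let $C$ be the left $\mathcal B$-module generated by the operators $[L_b\phi,\phi]$ with $0<|b|\le r$ and $\phi\in\mathcal B$. It consists of sums of commutators, because $f[a,\phi]=[fa,\phi]$ for $f\in\mathcal B$. By Lemma 2.1, $\delta C\subset\mathcal D_r^0$ for a product $\delta\in\mathcal B$ of root binomials.

Let $x$ be free. The values $(d_b/n_b)(x)$, $0<|b|\le r$, are coordinates on $\mathcal D_r^0/\mathfrak m_x\mathcal D_r^0$. The orbits $Wq^cx$ are pairwise distinct. Choose $\phi$ equal to $1$ at $q^bx$ and to $0$ at the other points $q^cx$ with $|c|\le r$. By (1.2), exactly one coordinate of $\delta[L_b\phi,\phi]$ is nonzero, the one indexed by $b$.

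By Nakayama's lemma, $H_x\mathcal D_r^0\subset C$ for some $H_x\notin\mathfrak m_x$. Take for $H$ a general linear combination of the $H_x$. ∎

The next lemma is a difference analogue of Losev's simplicity theorem for spherical rational Cherednik algebras [L]. Its proof uses both inequalities in (1.1).

**Lemma 4.2.** *A two-sided ideal $I\subset\mathcal A$ that contains a nonzero $N\in\mathcal B$ equals $\mathcal A$.*

*Proof.* It suffices to show that $I\cap\mathcal B\not\subset\mathfrak m_x$ for every $x$. We may assume $x=q^\xi u$ with $\xi$ dominant and $u\in U$. Let $W_x$ be the stabilizer of $x$ in $W$. The points $q^bx$ with $b$ regular dominant are Zariski dense, so we can fix such a $b$ with $N(q^bx)\ne0$. We need three observations.

(i) *If $c$ lies in the convex hull of $Wb$ and $q^cx\in Wq^bx$, then $c\in W_xb$.* Indeed, $|\xi+c|=|\xi+b|$, whereas $|c|\le|b|$ and $(\xi,c)\le(\xi,b)$. Both inequalities are therefore equalities. So $c=wb$, and $w\xi=\xi$ because $b$ is regular. Since $\xi+b$ is regular, $q^cx\in Wq^bx$ then forces $wu=u$.

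(ii) *If $|c|\le|b|$ and $q^{b+c}x\in Wx$, then $c=-b$.* Indeed, $\xi+b+c=w\xi$ for some $w$. Hence
$$|c|^2=|b|^2+2(b,\xi-w\xi)+|\xi-w\xi|^2,$$
and the last two terms are nonnegative. So $w\xi=\xi$.

(iii) *For $g(y)=A_b(y)A_{-b}(q^by)$, the function $1/g$ is regular at $x$.* The numerator of $g$ consists of factors $1-t_\alpha q_\alpha^jy^\alpha$ with $j\ge0$ and $1-t_\alpha q_\alpha^{-j}y^{-\alpha}$ with $j\ge1$, where $\alpha>0$. None vanishes at $x$, because $|x^\alpha|\le1$ and $q_\alpha<t_\alpha<1$.

Given $M$, choose $\phi\in N\mathcal B$ and $\psi\in\mathcal B$ with the following jets of order $M$:

- $\phi(q^by)\equiv 1/(|W_x|\,g(y))$ and $\psi(y)\equiv1$ at $y=x$;
- $\phi\equiv0$ at the points $q^cx\notin Wq^bx$ with $|c|\le|b|$;
- $\psi\equiv0$ at the points $q^cx\notin Wx$ with $|c|\le2|b|$.

This is possible by (iii), since $N(q^bx)\ne0$ and $q^bx$ has trivial stabilizer in $W$. The operator $a=L_b\,\phi\,L_{-b}\,\psi$ lies in $I$. It is the sum of the terms
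$$(L_b)_c(y)\,\phi(q^cy)\,(L_{-b})_{c'}(q^cy)\,\psi(q^{c+c'}y)\,S_{c+c'} .$$
These have a common denominator $\delta\in\mathcal B$ independent of $\phi$ and $\psi$.

By (i) and (ii), $\delta$ times such a term vanishes at $x$ to order $M$ unless $c=-c'=wb$ with $w\in W_x$. The remaining $|W_x|$ terms add up to $1$, to the same accuracy. Thus the coefficients of $\delta(a-1)$ vanish to order $M$ on $Wx$.

Let $E=\bigoplus_{|c|\le2|b|}\delta^{-1}\mathbf C[x]S_c$, a finitely generated $\mathcal B$-module. As $M$ is arbitrary, $1\in(I\cap E)+\mathfrak m_x^kE$ for all $k$. By Krull's intersection theorem, $I$ contains an element of $\mathcal B\setminus\mathfrak m_x$. ∎

## 5. Positive traces

Let $\tau$ be a positive trace. Extend its restriction to $\mathcal B$ to all Laurent polynomials by
$$\nu(g)=\tau\Big(|W|^{-1}\sum_{w\in W}wg\Big).$$
For a rational function $g$ put $g^{(b)}(x)=\bar g(q^{-b}x^{-1})$. On $U_b$ this is the complex conjugate of $g$. For any two operators,
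$$(a\rho(d))_0=\sum_ba_b\,d_b^{(b)} . \tag{5.1}$$

**Lemma 5.1.** *There is a meromorphic function $\omega$ on $\mathbb T$ with the following properties.*

(a) *For each $s>0$ there is a nonzero $h\in\mathbf C[x]$ such that $h\omega$ is holomorphic on $\{q^\xi u:|\xi|<s,\ u\in U\}$, and*
$$\nu(hg)=\int_{q^\xi U}hg\,\omega\qquad\text{for all } g\in\mathbf C[x],\ |\xi|<s .$$

(b) *The quotient $\omega/\Omega$ is holomorphic at every free point.*

(c) *The function $\omega$ is $\widehat W$-invariant and nonnegative on each $U_b$.*

*Proof.* Fix a regular $b\in\Lambda$, and take $H$ from Lemma 4.1 with $r=2|b|$. For $g\in\mathbf C[x]$ put
$$a=H\sum_{w\in W}w(g\,n_b)\,S_{wb}\in\mathcal A .$$
Then $a\rho(a)\in H\mathcal D_r$. So Lemma 4.1 and (5.1) give
$$\nu\big(h_b\,g\,g^{(b)}\big)\ge0,\qquad\text{where } h_b=H\,H^{(b)}\,n_b\,n_b^{(b)} . \tag{5.2}$$
In other words, $\eta\mapsto q^{(b,\eta)/2}\nu(h_bx^\eta)$ is a positive definite function on $P$. It is therefore bounded. The same holds with $b$ replaced by any $c\in Wb$.

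Let $h$ be the least common multiple of the $h_c$, $c\in Wb$. Then
$$|\nu(hx^\eta)|\le \mathrm{const}\cdot\min_{c\in Wb}q^{-(c,\eta)/2}.$$
Hence the series $\sum_\eta\nu(hx^\eta)x^{-\eta}$ converges on the tube of points $q^\xi u$ with $\xi$ interior to the convex hull of $-Wb/2$. Define $\omega$ on this tube as the sum divided by $h$.

If $h_1$ and $h_2$ arise from two choices, then $h_1h_2\omega$ has the same Laurent coefficients for both. So the definitions agree. Letting $b$ tend to infinity gives (a). Since $\nu$ is $W$-invariant, so is $\omega$.

For (b), let $x$ be free and take $b$ so large that $x$ lies in the tube. The points $q^{-c}\bar x^{-1}$ are free as well. By Lemma 4.1 we may therefore assume that $H$ and all $H^{(c)}$, $c\in Wb$, are nonzero at $x$. Each product $n_cn_c^{(c)}=n_c(x)\,n_{-c}(q^cx)$ divides the denominator $\prod_\alpha\theta_\alpha(t_\alpha x^\alpha)$ of $\Omega$. The numerator of $\Omega$ is nonzero at $x$. So $1/(h\Omega)$ is holomorphic at $x$, and so is $\omega/\Omega$.

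For (c), put $d=H\sum_wn_{-wb}S_{-wb}$. The equality $\tau(ad)=\tau(da)$ becomes
$$\nu(G)=\nu(S_{-b}G),\qquad G=H\,g\,n_b\cdot S_b(Hn_{-b}).$$
Take $h$ from (a) with $s>|b|$, and let $g$ run through the multiples of $h\cdot S_bh$. By (a),
$$\int_UG(x)\big(\omega(x)-\omega(q^bx)\big)=0$$
for all $G$ in a nonzero ideal. Hence $S_b\omega=\omega$. The regular elements generate $\Lambda$, so $\omega$ is $\widehat W$-invariant.

Finally, (5.2) and (a) give $\int_{U_b}|Hn_bhg|^2\,\omega\ge0$ for all $g$. So $\omega\ge0$ on $U_b$ for regular $b$. Every other $U_b$ is a $\Lambda$-translate of one of these. ∎

**Key Lemma 5.2.** *For every $a\in\mathcal A$,*
$$\sum_b\int_{U_b}|a_b|^2\,\omega\ \le\ \tau(a\rho(a)). \tag{5.3}$$

*Proof.* Let all shifts of $a$ have length at most $r$. Choose three auxiliary polynomials:

- a nonzero $\delta\in\mathcal B$ that clears the denominators of all $a_b^{(b)}$ and satisfies $\delta\,\mathcal D_r\,\rho(a)\subset\mathcal D_{2r}$;
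- $H_1$ from Lemma 4.1, for the radius $2r$;
- $h$ from Lemma 5.1(a), with $s>r$.

Put $H=\delta H_1\prod_wwh$. For $d\in\mathcal D_r$, both $Hd\,\rho(a)$ and $Hd\,\rho(Hd)$ lie in $H_1\mathcal D_{2r}$. Each term of (5.1) for these two products is a polynomial divisible by $h$. Applying Lemma 4.1, and then Lemma 5.1(a) on the torus $U_b$ for the term indexed by $b$, we get
$$\tau(Hd\,\rho(a))=\sum_b\int_{U_b}Hd_b\,\overline{a_b}\;\omega,\qquad \tau(Hd\,\rho(Hd))=\sum_b\int_{U_b}|Hd_b|^2\,\omega .$$
The Cauchy–Schwarz inequality for $\tau$ now gives
$$\Big|\int_\Gamma\psi\,\overline{\hat a}\;\omega\Big|^2\le\tau(a\rho(a))\int_\Gamma|\psi|^2\,\omega . \tag{5.4}$$
Here $\psi$ is any $W$-invariant function that vanishes on $U_b$ for $|b|>r$ and equals $Hn_bg_b$ on the other $U_b$, with $g_b$ a Laurent polynomial.

The densities $Hn_b\overline{a_b}\,\omega$ and $|Hn_b|^2\omega$ are continuous on $U_b$. By approximation, (5.4) therefore holds for bounded measurable $g_b$. Take $\psi=\hat a$ on the set where $|Hn_b|\ge\varepsilon$ and $|\hat a|\le1/\varepsilon$, and $\psi=0$ elsewhere. Letting $\varepsilon\to0$ gives (5.3). ∎

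*Proof of Theorem 1.1.* Only uniqueness remains. Apply (5.3) to $a=L_b$, with $b$ regular dominant. By (3.2), $|A_b|^2\Omega$ is bounded below on $U_b$. Hence $\omega/\Omega$ is integrable over $U_b$.

Suppose $\omega/\Omega$ has a pole along an irreducible hypersurface $Z$. By Lemma 5.1(b), $Z$ is a component of $x^{2\alpha}=q_\alpha^j$ for some $\alpha>0$ and $j\in\mathbf Z$. Choose a regular dominant $b$ with $b_\alpha\equiv j \pmod 2$. After translating $Z$ by an element of $\Lambda$, we may assume $j=-b_\alpha$.

Then $Z$ meets $U_b$ in a real hypersurface of $U_b$, which is not contained in any proper analytic subset of $Z$. Near a general point of this hypersurface, $|\omega/\Omega|$ is at least a constant times the inverse distance to it. This contradicts integrability.

So $\omega/\Omega$ is holomorphic on the compact manifold $\mathbb T/q^\Lambda$. Hence $\omega=\kappa\Omega$ for a constant $\kappa\ge0$.

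By (3.1) and (5.3), $\tau_1=\tau-\kappa\operatorname{Tr}$ is a positive trace. By the Cauchy–Schwarz inequality,
$$I=\{a:\tau_1(a\rho(a))=0\}=\{a:\tau_1(ad)=0\text{ for all }d\in\mathcal A\},$$
so $I$ is a two-sided ideal. By Lemma 5.1(a), it contains the nonzero element $\prod_wwh$ of $\mathcal B$. Lemma 4.2 gives $I=\mathcal A$, that is, $\tau_1=0$. ∎

## 6. Fourier transforms

*Proof of Theorem 1.2.* Since $\sigma\rho=\rho\sigma$, the functional $\operatorname{Tr}'\circ\,\sigma$ is a nonzero positive trace on $\mathcal A$. By Theorem 1.1 it equals $\kappa\operatorname{Tr}$ with $\kappa>0$. We show that $\kappa=1$.

Let $b\in\Lambda$ be regular dominant. Let $g\in\mathcal B'$ be $m_b$ plus a linear combination of $m_c$ with $|c|<|b|$. Then $(L_g)_c=A_c$ for $c\in Wb$. By (1.4), (3.1) and (3.2),
$$\int_{U'}|g|^2\,\Omega'=\kappa\operatorname{Tr}(L_g\rho(L_g))\ \ge\ \kappa\,|W|\int_U|F_b|^2\ \ge\ \kappa\,|W| . \tag{6.1}$$

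Let $p$ be a polynomial in the $x^{-\alpha}$, $\alpha\in R'_+$, with constant term $1$. Put $g=\sum_ww(x^bp)$ and let $b$ tend to infinity along a regular dominant ray. Then $g$ eventually has the form required in (6.1). By the Riemann–Lebesgue lemma, the left side of (6.1) tends to $|W|\int_{U'}|p|^2\Omega'$. Therefore
$$\kappa\le\int_{U'}|p|^2\,\Omega'=\int_{U'}\big|p(x)\,F'_0(x^{-1})\big|^2 .$$

For $0<r<1$, let $F^{r}$ be $F'_0(x^{-1})$ with every $x^{-\alpha}$ replaced by $rx^{-\alpha}$. The function $1/F^{r}$ is a uniform limit on $U'$ of polynomials $p$ of the above kind. As $r\to1$, the ratio $F'_0(x^{-1})/F^{r}$ tends to $1$ almost everywhere. It stays bounded, because $|1-z|\le2|1-rz|$ for $|z|=1$. Hence $\kappa\le1$.

The inverse $\sigma^{-1}$ also takes Macdonald operators to multiplication operators. The same argument with the two sides exchanged gives $\kappa^{-1}\le1$. So $\kappa=1$.

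The coefficients of the operators in (1.5) are Laurent polynomials in $t_\alpha^{1/2}$. By Lemma 2.1, their poles are cancelled by the zeros of $\Omega$ and $\Omega'$. Both sides of (1.5) are thus holomorphic in $\log t_\alpha$ for $q_\alpha<|t_\alpha|<1$. They agree for real $t_\alpha$, hence everywhere. ∎

*Proof of Theorem 1.3.* By (3.1), $\|\hat a\|^2=\operatorname{Tr}(a\rho(a))$. Let $\mathcal H_r\subset\mathcal H$ consist of the functions supported on the $U_b$ with $|b|\le r$.

By Lemma 4.1, the set $\{\hat a\}$ contains every invariant function in $\mathcal H_r$ of the form $Hn_bg_b$, with $g_b$ a Laurent polynomial. By (3.2), $|Hn_b|^2\Omega$ is bounded on $U_b$, and it is positive almost everywhere. So these functions are dense in $\mathcal H_r$. Theorem 1.2 and $\sigma\rho=\rho\sigma$ give $\|\widehat{\sigma(a)}\|=\|\hat a\|$. This proves (1).

By (1.4), $\mathcal F(L_g\hat a)=g\,\mathcal F\hat a$. Multiplication by $g$ is bounded on each $\mathcal H'_r$, and the functions $\mathcal F\hat a$ contain a dense subspace of each $\mathcal H'_r$. They therefore form a core for this normal operator. The elements of $\mathcal B'$ separate the $W$-orbits in $\Gamma'$, so the joint spectrum is simple. Exchanging the two sides gives the statement about $f$. This proves (2).

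At $x=q^{-b/2}u$ we have $q^{(b,b)/2}x^b=u^b$. So the automorphism $\gamma$ of Section 2 acts on the functions $\hat a$ as multiplication by the Gaussian. The relations between $\sigma$ and $\gamma$ hold on these functions, and by continuity on $\mathcal H$. Finally, apply $\sigma\gamma\sigma=\gamma^{-1}\sigma^{-1}\gamma^{-1}$ to $f\in\mathcal B$. Since $\gamma(f)=f$, this gives (1.6). ∎

The simplest case of the Plancherel identity is already nontrivial. If $b$ is minuscule, then $L_b$ has no shifts outside $Wb$, and Theorem 1.3 together with (3.2) gives
$$\int_{U'}|m_b|^2\,\Omega'=|Wb|\int_U|F_b|^2 .$$
For $A_1$, both sides equal $2+2(1-t)^2q+O(q^2)$.
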